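# The bootstrap is rate-optimal in high dimension under arbitrary dependence

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider simultaneous confidence regions for the mean of $n$ i.i.d. bounded vectors in $\mathbb R^d$, with no assumption on the dependence between coordinates. We prove that the unmodified Efron, Rademacher and Gaussian multiplier bootstraps have error $O(\log^{3/2}(dn)/\sqrt n)$, with or without studentization. The best previous bound in this generality was $(\log^5(dn)/n)^{1/4}$. For $d\ge n$, we show that no procedure estimates the law of the maximum at a better rate. Consistent estimation is therefore possible exactly when $\log^3d=o(n)$, and the bootstrap achieves it. We also prove the sharp Berry–Esseen bound conjectured by Chernozhukov, Chetverikov, Kato and Koike whenever $d$ is at least a fixed power of $n$.

## 1. Introduction

Let $Y^1,\dots,Y^n$ be i.i.d. vectors in $\mathbb R^d$ with mean $\mu$ and coordinate standard deviations $\sigma_j>0$. Arlot, Blanchard and Roquain [1] built confidence regions for $\mu$ by resampling, for $d\gg n$ and unknown dependence. Their guarantees require symmetric data and add a remainder to the resampled quantile. They observed that the raw quantile appears almost exact. They left open its nonasymptotic justification, the treatment of studentized data, and the question of optimality. We address these questions for maximum statistics.

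### 1.1 Results

Throughout, $C,c>0$ are absolute constants. Inequalities between vectors are coordinatewise, and adding a scalar to a vector adds it to every coordinate. Assume

$$|Y^1_j-\mu_j|\le B\sigma_j\quad\text{a.s. for all }j. \tag{1}$$

Put
$$S=\sqrt n(\bar Y-\mu),\qquad S^*=\frac1{\sqrt n}\sum_{i=1}^n w_i(Y^i-\bar Y).$$
The weights $w$ are independent of the data. They are either Efron's multinomial weights, i.i.d. Rademacher, or i.i.d. standard normal. Write $P^*$ for probability given the data. Let
$$\phi(x)=\max_j|x_j|/c_j\qquad\text{or}\qquad\phi(x)=\max_jx_j/c_j,$$
where the $c_j$ are either arbitrary positive constants or the empirical standard deviations $\hat\sigma_j$ (with any convention if $\hat\sigma_j=0$). The raw resampled quantile is
$$\hat q_\alpha=\inf\{t:P^*(\phi(S^*)>t)\le\alpha\}.$$
Finally, let $g=E\|Z\|_\infty$, where $Z$ is centered Gaussian with covariance equal to the correlation matrix of $Y^1$. Then $\sqrt{2/\pi}\le g\le\sqrt{2\log 2d}$.

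**Theorem 1 (bootstrap).** Assume (1) and put $\varepsilon=Bg\log(edn)/\sqrt n$.

(a) For each closed rectangle $R$, with probability at least $1-n^{-2}$,
$$|P^*(S^*\in R)-P(S\in R)|\le C\varepsilon.$$

(b) With probability at least $1-n^{-1}$,
$$\sup_t|P^*(\phi(S^*)\le t)-P(\phi(S)\le t)|\le C\varepsilon.$$

(c) For all $\alpha\in(0,1)$,
$$|P(\phi(S)>\hat q_\alpha)-\alpha|\le C\varepsilon.$$

If (1) is replaced by $E\exp(|Y^1_j-\mu_j|/(B\sigma_j))\le2$, the same conclusions hold with $\varepsilon=B\log(en)\log^{3/2}(edn)/\sqrt n$.

Applying (c) to the true null coordinates shows, by [1, Part II, Theorem 3.2], that the step-down test based on raw quantiles has family-wise error at most $\alpha+C\varepsilon$.

**Theorem 2 (no procedure does better).** Let $n$ exceed an absolute constant and let $d\ge n$. For every estimator $\hat F$ based on $Y^1,\dots,Y^n$, there is a distribution satisfying (1) with $B=3$ under which, with probability at least $1/3$,
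$$\sup_t|\hat F(t)-P(\|S\|_\infty\le t)|\ge c\min\Big\{1,\frac{\log^{3/2}d}{\sqrt n}\Big\}.$$

The upper bound uses a new Gaussian approximation. Let $\xi_1,\dots,\xi_n$ be independent centered vectors in $\mathbb R^d$, and put

$$W=\sum_i\xi_i,\qquad\|\xi_i\|_\infty\le\delta\ \text{ a.s.},\qquad\Sigma=\operatorname{Cov}W,\qquad Z\sim N(0,\Sigma). \tag{2}$$

**Theorem 3 (Berry–Esseen bound).** Assume (2) with $\delta\le1$ and $\Sigma_{jj}=1$ for all $j$. Put $g=E\|Z\|_\infty$. Then
$$\sup_{R\text{ rectangle}}|P(W\in R)-P(Z\in R)|\le C\delta g\log(ed/\delta).$$

**Theorem 4 (expected maxima).** Assume only (2). For every $b\in\mathbb R^d$,
$$\big|E\max_j(W_j-b_j)-E\max_j(Z_j-b_j)\big|\le2080\,\delta\log(ed).$$

Multiplying the $\xi_i$ by independent signs $\epsilon_i$ preserves (2). Hence
$$\Big|E\big\|\textstyle\sum_i\xi_i\big\|_\infty-E\big\|\sum_i\epsilon_i\xi_i\big\|_\infty\Big|\le C\delta\log(ed).$$
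This is a symmetrization inequality with constant one for asymmetric data, of the kind conjectured after Proposition 2.4 of [1, Part I].

### 1.2 Previous results

**Bootstrap.** Following [2, 3], Chernozhukov, Chetverikov, Kato and Koike [4] proved (c) with error $C(B^2\log^5(dn)/n)^{1/4}$ under arbitrary dependence. Faster rates have required additional structure:

- a lower bound on the eigenvalues of the correlation matrix [5];
- pairwise correlations bounded away from $\pm1$ [6];
- sub-Gaussianity of every $Y_j\pm Y_k$ on the scale of its own standard deviation, which (1) does not imply (Lopes and Masini [7]).

The recent bootstrap results of Chernozhukov and Chetverikov [8] for bounded data still require $\log d=o(n^{1/5})$ under arbitrary correlation. The obstacle is that comparing Gaussian laws through the largest entry of $\hat\Sigma-\Sigma$ loses a square root when $\Sigma$ is degenerate [4]. Our proof does not use that comparison.

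Zinovev [9] showed that the remainder in [1] cannot in general be dropped while keeping the exact level, and constructed a different valid threshold for symmetric data. Theorem 1 bounds what is lost by dropping the remainder.

**Gaussian approximation.** For unrestricted $\Sigma$, Gao and Zhang [10] obtained the rate $n^{-1/3}$, and [7, 11] obtained $n^{-1/2}$, up to logarithms. The main bound of Chernozhukov, Chetverikov, Kato and Koike [11] is
$$C\delta g\log(ed)\sqrt{1+\log_+\frac1{\delta\sqrt{\log(ed)}}}.$$
They prove lower bounds of order $\delta g\log(ed)$ and conjecture that the square-root factor can be removed. Bounds without it were known under nondegeneracy assumptions [11, 12]. Since $n\delta^2\ge1$, Theorem 3 proves the conjecture when $d\ge n^a$, with a constant depending only on $a>0$. The lower bounds of [11] concern the Gaussian approximation, whereas Theorem 2 concerns all procedures.

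**Scope.** We do not settle the conjecture when $d=n^{o(1)}$. Theorem 1(a) holds for each rectangle, and we do not claim it simultaneously for all rectangles. Our constants are not optimized.

### 1.3 Method

We use Slepian interpolation with exchangeable pairs as in [5], logistic smoothing and boundary layers as in [11], and the log-concavity of the first derivatives of orthant probabilities, which is central in [7]. There are two new ingredients.

First, the interpolation error is controlled by a Fisher information. Bounding it separately at every scale costs an extra logarithm. We instead make a nonlinear change of variables which turns the test function into a strict super- or subsolution of the heat equation. The surplus is a multiple of the same Fisher information and absorbs the error. The price is paid once, at the endpoints.

Second, we show that bootstrap quantiles concentrate at the scale $\delta\log(ed/\delta)$. It then suffices to apply the central limit theorem jointly in the data and the weights.

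## 2. An entropic change of variables

In this section we assume only (2). Put $\beta=1/(1920\delta)$ and let $u$ be one of the functions
$$u^{\max}(x)=\frac1\beta\log\sum_je^{\beta x_j},\qquad u^{\rm out}(x)=1-\frac1{1+\sum_je^{\beta x_j}}.$$
The derivatives $u_j=\partial_ju$ are positive and satisfy $\sum_ju_j\le M$, where $M=1$ in the first case and $M=\beta$ in the second. For $t\in[0,1]$ define
$$U_t(x)=Eu(x+\sqrt tZ),\qquad f_j=\partial_jU_t,\qquad F=\sum_jf_j,$$
$$\psi_j=\log(d\,f_j),\qquad\nu_j=-\nabla^2\psi_j.$$
We often suppress $t$, and we treat derivatives as multilinear forms.

**Lemma 1.** For all $x,h\in\mathbb R^d$,
$$\|\nabla\psi_j\|_1\le3\beta,\qquad 0\le\nu_j[h,h]\le2\beta^2\|h\|_\infty^2,\qquad\sum_jf_j\nu_j[h,h]\le2\beta^2\sum_jf_jh_j^2.$$

*Proof.* There are $k\in\{1,2\}$ and a subprobability vector $\pi(x)$, proportional to $(u_j(x))_j$, such that
$$\nabla\log u_j=\beta(e_j-k\pi),\qquad-\nabla^2\log u_j[h,h]=k\beta^2\Big(\sum_l\pi_lh_l^2-(\pi\cdot h)^2\Big).$$
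Since $\pi_l\sum_ju_j\le u_l$, the lemma holds at $t=0$.

For $t>0$, let $E_j$ denote expectation tilted by $u_j(x+\sqrt tZ)/f_j(x)$. Then
$$\nabla\psi_j=E_j\nabla\log u_j,\qquad\nu_j=-E_j\nabla^2\log u_j-\operatorname{Cov}_j(\nabla\log u_j).$$
This gives all the upper bounds. Finally, $\nu_j\ge0$ by Prékopa's theorem that marginals of log-concave functions are log-concave [13]. ∎

For $|\lambda|\le160\delta$ we have $3\beta|\lambda|\le1/4$. By the contraction principle in $\ell_\infty$, the equation
$$y=x+\lambda\psi(x)$$
has a unique solution $x=x_t(y)$. It is smooth in $(y,t,\lambda)$ by the implicit function theorem. Define
$$V_t(y)=U_t(x)+\lambda F(x),\qquad G_t(y)=(\nabla F)(x),\qquad x=x_t(y).$$
Taking total differentials,
$$\mathrm dy_j=\mathrm dx_j+\lambda\,\mathrm d\psi_j+\psi_j\,\mathrm d\lambda,\qquad \mathrm dV=\partial_tU\,\mathrm dt+\sum_jf_j(\mathrm dx_j+\lambda\,\mathrm d\psi_j)+F\,\mathrm d\lambda.$$
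Therefore

$$\partial_jV(y)=f_j(x),\qquad\partial_tV(y)=(\partial_tU)(x),\qquad\partial_\lambda V=\sum_jf_j\big(1-\log(d\,f_j)\big)\le1. \tag{3}$$

At $\lambda=0$ we have $V=U$. Also $U$ is increasing and $\psi_j\le\log(dM)$. Thus for $\lambda>0$,

$$U(y-\lambda\log(dM))\le U(x(y))\le V(y)\le U(y)+\lambda. \tag{4}$$

For $\lambda<0$, all three inequalities are reversed.

From now on $\lambda=\pm160\delta$. At the point $x=x(y)$, put
$$A=D\psi=(\partial_{jk}U/f_j)_{j,k},\qquad J=Dx=(I+\lambda A)^{-1},\qquad\langle h,h'\rangle_f=\sum_jf_jh_jh_j'.$$
The matrix $A$ is self-adjoint for $\langle\cdot,\cdot\rangle_f$ and has norm at most $3\beta$ on $\ell_\infty$. By duality and interpolation, the same bound holds on the weighted spaces $\ell_1(f)$ and $\ell_2(f)$. So $J$ has norm at most $4/3$ on all three spaces. Define
$$a(h)=AJh=\partial_h(\psi\circ x),\qquad Q(h)=\|a(h)\|_f^2,\qquad N(h)=\sum_jf_j\nu_j[Jh,Jh].$$
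Here $\partial_h$ is the directional derivative in $y$, and $Q$ is the Fisher information mentioned above.

**Lemma 2.** For all $y,h,h'$:

1. $\operatorname{sgn}(\lambda)\big(\nabla^2U(x)-\nabla^2V(y)\big)[h,h]\ge120\,\delta\,Q(h)$.
2. $|\nabla^3V(y)[h',h,h]|\le\|h'\|_\infty\big(Q(h)+\tfrac43N(h)\big)$.
3. $\|\partial_ha(h')\|_f^2\le7\beta^2\|h'\|_\infty^2N(h)$.
4. $N(h)\le3Q(h)-2\,h\cdot\partial_hG(y)$.

*Proof.* Write $a=a(h)$. Then $h=Jh+\lambda a$ and $Ah=a+\lambda Aa$, so
$$\tfrac34Q(h)\le\langle Ah,a\rangle_f\le\tfrac54Q(h).$$
We have $\nabla^2U[h,h]=\langle h,Ah\rangle_f$, and (3) gives $\nabla^2V[h,h]=\langle h,a\rangle_f$. The difference is $\lambda\langle h,Aa\rangle_f=\lambda\langle Ah,a\rangle_f$. This proves part 1.

Differentiating $\psi\circ x$ twice and using $D^2x=-\lambda D^2(\psi\circ x)$ gives
$$\partial_ha(h')=-J\big(\nu_j[Jh,Jh']\big)_{j\le d}.$$
Part 2 follows from the $\ell_1(f)$ bound on $J$, the inequality $\nu_j\ge0$, and the formula
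$$\nabla^3V[h',h,h]=\sum_jh_j'f_j\big(a_j^2+\partial_ha_j(h)\big).$$
Part 3 follows from the $\ell_2(f)$ bound on $J$ and
$$\nu_j[Jh,Jh']^2\le\nu_j[Jh,Jh]\cdot2\beta^2(4/3)^2\|h'\|_\infty^2.$$

Finally,
$$h\cdot\partial_hG=\nabla^2F(x)[Jh,h]=\langle a,Ah\rangle_f-N(h)-\lambda\sum_jf_j\nu_j[Jh,a].$$
By Cauchy–Schwarz and the last bound in Lemma 1, the final term has absolute value at most $\frac{\sqrt2}{12}\sqrt{N(h)Q(h)}$. Hence $h\cdot\partial_hG\le\frac32Q(h)-\frac12N(h)$, which is part 4. ∎

**Proposition 3.** For $b\in\mathbb R^d$, put $D_t(b)=|E\,W\cdot G_t(\sqrt{1-t}\,W-b)|$. Then
$$\operatorname{sgn}(\lambda)\big(EV_0(W-b)-V_1(-b)\big)\le6\delta\int_0^1\frac{D_t(b)}{\sqrt{1-t}}\,dt.$$

*Proof.* Fix $t\in(0,1)$, and put $s=\sqrt{1-t}$ and $y=sW-b$. Let $\xi_i'$ be independent copies of the $\xi_i$, and put
$$\Delta_i=\xi_i'-\xi_i,\qquad y_{i\theta}=y+\theta s\Delta_i.$$
Using subscripts for the evaluation point, define
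$$\mathcal I=\sum_iEQ_y(\xi_i'),\qquad\mathcal Q=\sum_iE\int_0^1Q_{y_{i\theta}}(\Delta_i)\,d\theta,\qquad\mathcal N=\sum_iE\int_0^1N_{y_{i\theta}}(\Delta_i)\,d\theta.$$
These are finite because the summands are bounded.

*Step 1: the derivative of the interpolation.* By exchangeability and centering,
$$E\,\xi_i\cdot\nabla V(y)=E\,\xi_i'\cdot\big(\nabla V(y_{i1})-\nabla V(y)\big).$$
Apply Taylor's formula and use $E\nabla^2V(y)[\xi_i',\xi_i]=0$ to get
$$\frac1sE\,\xi_i\cdot\nabla V(y)=E\nabla^2V(y)[\xi_i',\xi_i']+sE\int_0^1(1-\theta)\nabla^3V(y_{i\theta})[\xi_i',\Delta_i,\Delta_i]\,d\theta.$$
Let $\Psi(t)=EV_t(sW-b)$. By (3) and the heat equation for $U$,
$$2\Psi'(t)=\sum_iE\nabla^2U(x(y))[\xi_i',\xi_i']-\frac1sE\,W\cdot\nabla V(y).$$
Parts 1 and 2 of Lemma 2 therefore give

$$2\operatorname{sgn}(\lambda)\Psi'(t)\ge120\,\delta\,\mathcal I-\delta\big(\mathcal Q+\tfrac43\mathcal N\big). \tag{5}$$

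*Step 2: bounding $\mathcal N$.* Again by exchangeability and centering,
$$sE\int_0^1\Delta_i\cdot\partial_{\Delta_i}G(y_{i\theta})\,d\theta=E\,\Delta_i\cdot\big(G(y_{i1})-G(y)\big)=2E\,\xi_i\cdot G(y).$$
So part 4 of Lemma 2 yields

$$\mathcal N\le3\mathcal Q+4D_t(b)/s. \tag{6}$$

*Step 3: bounding $\mathcal Q$.* Fix $i$ and write $a_\theta$ for $a$ at $y_{i\theta}$. Since $\|a_\theta(\Delta_i)\|_\infty\le8\beta\delta<\log2$, each weight $f_j$ varies by a factor at most $2$ along this segment. Moreover,
$$a_\theta(\Delta_i)=a_0(\xi_i')-a_1(\xi_i)+s\int_0^\theta\partial_{\Delta_i}a_\tau(\xi_i')\,d\tau+s\int_\theta^1\partial_{\Delta_i}a_\tau(\xi_i)\,d\tau.$$
By part 3 of Lemma 2,
$$Q_{y_{i\theta}}(\Delta_i)\le6\Big(Q_y(\xi_i')+Q_{y_{i1}}(\xi_i)+7\beta^2\delta^2\int_0^1N_{y_{i\tau}}(\Delta_i)\,d\tau\Big).$$
The first two terms on the right have the same expectation. Thus

$$\mathcal Q\le12\,\mathcal I+\mathcal N/6. \tag{7}$$

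Inequalities (6) and (7) give $\mathcal N\le72\mathcal I+8D_t(b)/s$, and then
$$\mathcal Q+\tfrac43\mathcal N\le120\,\mathcal I+12D_t(b)/s.$$
The terms in $\mathcal I$ cancel in (5), leaving $\operatorname{sgn}(\lambda)\Psi'(t)\ge-6\delta D_t(b)/s$. Integrate over $t$. ∎

**Proof of Theorem 4.** Take $u=u^{\max}$. Then $F\equiv1$, so $G=0$. Use Proposition 3 and (4) with both signs of $\lambda$, together with $u(x+\tau)=u(x)+\tau$. This gives
$$|Eu(W-b)-Eu(Z-b)|\le160\,\delta\log(ed).$$
It remains to note that $0\le u(x)-\max_jx_j\le1920\,\delta\log d$. ∎

## 3. Proof of Theorem 3

### 3.1 Gaussian boundary estimates

The next lemma uses Nazarov's nearest-point argument [14]. Estimates of this type appear in [6, 11], and we include a proof. Assume $\Sigma_{jj}=1$ for all $j$. Write $\Phi(b)=P(Z\le b)$, and denote its partial derivatives by $\Phi_j$ and $\Phi_{jk}$.

**Lemma 4.** For $r\ge0$,

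$$\Phi(b+r)-\Phi(b)\le gr. \tag{8}$$

If $\Sigma$ is nonsingular, then $\Phi_{jk}\ge0$ for $j\ne k$, and for every $K\ge1$,

$$\sum_k\Phi_{jk}=\sum_{k\ne j}(1-\Sigma_{jk})\Phi_{jk}-b_j\Phi_j, \tag{9}$$

$$\sum_j|b_j|\Phi_j+\sum_{j<k}(1-\Sigma_{jk})\sqrt{1+\Sigma_{jk}}\,\Phi_{jk}\le CK^2\big(\Phi(b+1/K)-\Phi(b)\big)+Cd^2e^{-K^2/4}. \tag{10}$$

*Proof.* By approximation, we may assume $\Sigma$ nonsingular in (8) too. Write $Z_j=v_j\cdot\gamma$, where $\gamma$ is standard normal and the $v_j$ are linearly independent unit vectors. Let $\mathcal P=\{z:v_j\cdot z\le b_j\ \forall j\}$. Let $\varphi_1,\varphi_2$ be the standard normal densities in dimensions one and two. Then
$$\Phi_j=\varphi_1(b_j)\pi_j,\qquad\pi_j=P(Z_k-\Sigma_{jk}Z_j\le b_k-\Sigma_{jk}b_j\ \ \forall k\ne j).$$
The factor $\pi_j$ is constant when $b$ moves in the direction $\Sigma e_j$. Hence $\sum_k\Sigma_{jk}\Phi_{jk}=-b_j\Phi_j$, which gives (9).

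Let $\mathcal E_j$ be the event that $\gamma\notin\mathcal P$ and its nearest point in $\mathcal P$ lies in the relative interior of facet $j$. Up to a null set, this is the intersection of $\{Z_j>b_j\}$ with the independent event defining $\pi_j$. So $E[Z_j;\mathcal E_j]=\Phi_j$. The events $\mathcal E_j$ are disjoint, hence $\sum_j\Phi_j\le g$. This proves (8).

If $|b_j|\le K$, the part of $\mathcal E_j$ within distance $1/K$ of $\mathcal P$ has probability
$$\pi_j\int_0^{1/K}\varphi_1(b_j+r)\,dr\ge cK^{-2}|b_j|\Phi_j.$$

For $j<k$, put $\theta=\arccos\Sigma_{jk}$. Let $z_{jk}\in\operatorname{span}(v_j,v_k)$ satisfy $v_j\cdot z_{jk}=b_j$ and $v_k\cdot z_{jk}=b_k$. Then
$$\Phi_{jk}=\frac{\varphi_2(z_{jk})\pi_{jk}}{\sin\theta},\qquad\pi_{jk}=P(Z\le b\mid Z_j=b_j,Z_k=b_k).$$
The $(j,k)$ term in (10) is therefore at most $\theta\varphi_2(z_{jk})\pi_{jk}$.

The normal cone of the ridge $(j,k)$ is a planar sector of angle $\theta$. Consider the exterior points within distance $1/K$ of $\mathcal P$ whose nearest point lies in the relative interior of this ridge. If $|z_{jk}|\le K$, they have Gaussian measure at least $cK^{-2}\theta\varphi_2(z_{jk})\pi_{jk}$.

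All these facet and ridge regions are disjoint and lie in $\{Z\le b+1/K\}\setminus\{Z\le b\}$. Each term of (10) with $|b_j|>K$ or $|z_{jk}|>K$ is at most $Ce^{-K^2/4}$. Summing proves (10). ∎

### 3.2 Reductions

Passing to $(W,-W)$, it suffices to bound
$$\rho=\sup_b|P(W\le b)-\Phi(b)|.$$
We may assume $\Sigma$ is nonsingular. Indeed, replace $W$ by $\sqrt{1-\eta^2}\,W+\eta\epsilon$, where $\epsilon$ is an independent vector of i.i.d. signs, and let $\eta\downarrow0$. Put $L=\log(ed/\delta)$. We may assume that $\delta L$ is below a small absolute constant, since otherwise the theorem is trivial.

Take $u=u^{\rm out}$. Directly from its definition,

$$\mathbf 1\{x\not\le L/\beta\}-\delta\le u(x)\le\mathbf 1\{x\not\le-L/\beta\}+\delta. \tag{11}$$

Put $\tilde U_t=U_t\circ x_t$. By (4) and (11), with $\kappa=C\delta L$, both $T=V_t$ and $T=\tilde U_t$ satisfy

$$P(y+\sqrt tZ\not\le\kappa)-C\delta\le T(y)\le P(y+\sqrt tZ\not\le-\kappa)+C\delta. \tag{12}$$

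### 3.3 Bounding $D_t$

By Bernstein's inequality, outside an event of probability at most $\delta^4/d$,

$$|W_j|\le C\sqrt L,\qquad|W_j+W_k|\le C\Big(\sqrt{L(1+\Sigma_{jk})}+\delta L\Big)\quad\text{for all }j,k. \tag{13}$$

Lemma 1 gives $\|\nabla F\|_1\le\sum_{j,k}|\partial_{jk}U|\le3\beta F\le3\beta^2$. Also $E\|W\|_\infty^2\le d$. By Cauchy–Schwarz, the exceptional event contributes at most $C$ to $D_t$.

Let $\Gamma_j=(\gamma_j-\gamma_0)/\beta$, where $\gamma_0,\dots,\gamma_d$ are now independent standard Gumbel variables. Then $u(x)=P(x+\Gamma\not\le0)$, so
$$U_t(x)=1-E_\Gamma\Phi(b'),\qquad b'=-(x+\Gamma)/\sqrt t.$$
By (9),
$$W\cdot\nabla F(x)=-\frac1tE_\Gamma\Big[\sum_{j<k}(W_j+W_k)(1-\Sigma_{jk})\Phi_{jk}(b')-\sum_jW_jb_j'\Phi_j(b')\Big].$$
Put $K=\sqrt{8\log(ed/t)}$ and $r=\sqrt t/K$, so that $d^2e^{-K^2/4}\le t^2$. Insert (13) and apply (10). The term $\delta L$ in (13) contributes at most $C\delta L\sum_{j\ne k}|\partial_{jk}U|\le CLF$. Thus, on the event (13) and for every $x$,

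$$|W\cdot\nabla F(x)|\le\frac{C\sqrt L}{r^2}\big(U_t(x)-U_t(x-r)\big)+CLF(x)+C\sqrt L. \tag{14}$$

Let $\mathbf 1$ denote the all-ones vector. Every coordinate of $J\mathbf 1=\mathbf 1-\lambda AJ\mathbf 1$ is at least $2/3$. Consequently,
$$x(y-2r)\le x(y)-r,\qquad F(x(y))\le\tfrac32\partial_{\mathbf 1}\tilde U_t(y).$$
Fix $b$ and put $H_t(\tau)=E\tilde U_t(\sqrt{1-t}\,W-b+\tau)$. Taking expectations in (14) gives

$$D_t(b-\tau)\le\frac{C\sqrt L}{r^2}\big(H_t(\tau)-H_t(\tau-2r)\big)+CLH_t'(\tau)+C\sqrt L. \tag{15}$$

### 3.4 Averaging over the threshold

Take $Z$ independent of $W$. Conditioning on $Z$ shows that the distribution function of $\sqrt{1-t}\,W+\sqrt tZ$ is within $\rho$ of $\Phi$. By (8) and (12), for every $\ell\ge\delta L$ and every $\tau$,
$$0\le H_t(\tau+\ell)-H_t(\tau)\le C(g\ell+\rho).$$
We also have the identity
$$\int_0^\ell\big(H_t(\tau)-H_t(\tau-2r)\big)\,d\tau=\int_0^{2r}\big(H_t(\ell-\tau)-H_t(-\tau)\big)\,d\tau.$$
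Averaging (15) therefore gives
$$\frac1\ell\int_0^\ell D_t(b-\tau)\,d\tau\le C\Big(\sqrt{\frac{L\log(ed/t)}t}+L\Big)\Big(g+\frac\rho\ell\Big).$$
The first factor has integral at most $CL$ against $dt/\sqrt{1-t}$. By Proposition 3,

$$\frac{\operatorname{sgn}(\lambda)}\ell\int_0^\ell\big(EV_0(W-b+\tau)-V_1(\tau-b)\big)\,d\tau\le C\delta L\Big(g+\frac\rho\ell\Big). \tag{16}$$

For $\tau\in[0,\ell]$, (12) gives
$$P(W\not\le b+\kappa)-C\delta\le EV_0(W-b+\tau)\le P(W\not\le b-\ell-\kappa)+C\delta.$$
By (8) and (12), $V_1(\tau-b)$ is within $Cg\ell$ of both $P(Z\not\le b+\kappa)$ and $P(Z\not\le b-\ell-\kappa)$. Use (16) with each sign of $\lambda$ and take the supremum over $b$. For an absolute constant $C_1\ge1$, we obtain
$$\rho\le C_1g\ell+C_1\delta L\rho/\ell.$$
Choosing $\ell=2C_1\delta L$ gives $\rho\le4C_1^2\delta gL$. ∎

## 4. The bootstrap

### 4.1 Concentration of resampled probabilities

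We use auxiliary weights $\omega_i$, i.i.d. uniform on $[-\sqrt3,\sqrt3]$. They are bounded, have variance one, and allow integration by parts.

**Lemma 5.** Under the assumptions of Theorem 3, fix $b\in\mathbb R^d$ and $z\ge L=\log(ed/\delta)$. With probability at least $1-4e^{-z}$,
$$\Big|P_\omega\Big(\sum_i\omega_i\xi_i\le b\Big)-\Phi(b)\Big|\le C\delta gz.$$

*Proof.* We may assume $\delta L$ is small. With $u=u^{\rm out}$, put
$$H(\tau)=E_\omega u\Big(\sum_i\omega_i\xi_i-b+\tau\Big).$$
Let $H_i$ be the same function with the $i$th summand deleted.

*Step 1: the effect of deleting one observation.* Put $m(s)=\operatorname{sgn}(s)(\sqrt3-|s|)$. For every smooth $\chi$,
$$E\chi(\omega_i)-\chi(0)=E[m(\omega_i)\chi'(\omega_i)].$$
Evaluating $u_j$ at $\sum_i\omega_i\xi_i-b+\tau$, define
$$p_j=E_\omega u_j,\qquad p=\sum_jp_j=H'(\tau),\qquad m_{ij}=E_\omega[m(\omega_i)u_j]/p_j.$$
Then $H(\tau)-H_i(\tau)=\sum_j\xi_{ij}p_jm_{ij}$.

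The variables $m(\omega_i)$ are independent, centered and bounded by $\sqrt3$, and $u_j\le\beta$. Jensen's inequality under the tilted measure, followed by Hoeffding's lemma, gives
$$\exp\Big(\sum_i\theta_im_{ij}\Big)\le\frac\beta{p_j}\exp\Big(\frac32\sum_i\theta_i^2\Big)\qquad(\theta\in\mathbb R^n).$$
Taking $\theta_i=m_{ij}/3$ yields $\sum_im_{ij}^2\le6\log(\beta/p_j)$. This is the usual level-one inequality. By Cauchy–Schwarz and concavity of the logarithm,

$$|H-H_i|\le\sqrt3\,\delta p,\qquad\sum_i(H-H_i)^2\le6\delta^2p^2\log(d\beta/p). \tag{17}$$

*Step 2: a regularized quantile concentrates.* For a deterministic $v\in\mathbb R$, define $q$ and $q_i$ by
$$H(q)+q=v,\qquad H_i(q_i)+q_i=v.$$
Put $p=H'(q)$. Each $\log u_j$ is $3\beta$-Lipschitz in $\ell_\infty$, so $H_i'\ge p/2$ on $[q-4\delta,q+4\delta]$. By the first bound in (17), $q_i$ lies in this interval, and
$$|q-q_i|\le\frac{2|H(q)-H_i(q)|}{p+1}.$$
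Hence, for every realization of the data,
$$|q-q_i|\le4\delta,\qquad\sum_i(q-q_i)^2\le C\delta^2L.$$

The variable $q_i$ does not depend on $\xi_i$. The modified logarithmic Sobolev inequality [15, Theorem 6.6] therefore gives, for all real $\theta$,
$$\operatorname{Ent}(e^{\theta q})\le\sum_iE\Big[e^{\theta q}\big(e^{-\theta(q-q_i)}-1+\theta(q-q_i)\big)\Big].$$
For $|\theta|\le1/(4\delta)$, the right side is at most $C\theta^2\delta^2L\,Ee^{\theta q}$. Herbst's argument gives $\log Ee^{\theta(q-Eq)}\le C\theta^2\delta^2L$ in this range. Taking $\theta=\pm1/(4\delta)$, we obtain

$$P(|q-Eq|>\eta)\le e^{-z},\qquad\eta=C\delta z. \tag{18}$$

*Step 3: locating the quantile.* Unconditionally, the vectors $\omega_i\xi_i$ are independent, centered and bounded by $\sqrt3\delta$, and their sum has covariance $\Sigma$. Put $v_0=1-\Phi(b)$. Theorem 3, (8) and (11) give
$$|EH(\tau)-v_0|\le C\delta gL+g|\tau|.$$

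Suppose that $P(H(0)>v)>e^{-z}$. Then $v<1$. Since $\{H(0)>v\}=\{q<0\}$, (18) forces $Eq\le\eta$. So $q\le2\eta$ with probability at least $1-e^{-z}$, and on this event $v\le H(2\eta)+2\eta$. Consequently,
$$v\le EH(2\eta)+2\eta+e^{-z}\le v_0+C\delta gz.$$
In the same way, $P(H(0)<v)>e^{-z}$ implies $v\ge v_0-C\delta gz$.

Thus $|H(0)-v_0|\le C\delta gz$ with probability at least $1-2e^{-z}$. Apply this at $b\pm L/\beta$ and use (11) and (8). ∎

### 4.2 Proof of Theorem 1

Assume (1) first. Standardize so that $\mu=0$ and $\sigma_j=1$, and replace $Y^i$ by $(Y^i,-Y^i)$. This leaves $g$ unchanged. It reduces rectangles and sublevel sets of $\phi$ to orthants $\{x\le b\}$, where infinite entries of $b$ are obtained as limits. Put $\delta=B/\sqrt n$ and, from now on, $L=\log(edn)\ge\log(ed/\delta)$. We may assume $\varepsilon$ is small.

*Step 1: a fixed orthant.* Theorem 3 gives

$$\sup_b|P(S\le b)-\Phi(b)|\le C\varepsilon. \tag{19}$$

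By Bernstein's inequality, with probability at least $1-e^{-5L}$, we have

$$\max_j|\hat\sigma_j-1|\le C\delta\sqrt L\le\tfrac12, \tag{20}$$

as well as $\|\bar Y\|_\infty\le C\sqrt{L/n}$ and
$$\frac1n\sum_i(Y_j^i-Y_k^i)^2\le2E(Z_j-Z_k)^2+C\delta^2L\quad\text{for all }j,k.$$

Work on this event. Let $\hat Z$ be conditionally centered Gaussian with the empirical covariance. Its increments are dominated by those of $\sqrt2Z+C\delta\sqrt L\,\gamma$, where $\gamma$ is an independent standard normal vector. The coordinates come in opposite pairs, so the Sudakov–Fernique inequality gives
$$E^*\|\hat Z\|_\infty\le\sqrt2g+C\delta L\le Cg.$$

For Efron weights, Rademacher weights and the uniform weights $\omega$, the vector $S^*$ is conditionally distributed as a sum of $n$ independent centered vectors bounded by $C\delta$. Its covariance is that of $\hat Z$. Divide the coordinates by $\hat\sigma_j$ and apply Theorem 3 conditionally:
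$$\sup_b|P^*(S^*\le b)-P^*(\hat Z\le b)|\le C\varepsilon.$$
For Gaussian weights, the left side is zero. So the four conditional distribution functions agree within $C\varepsilon$.

For uniform weights, $S^*$ differs from $n^{-1/2}\sum_i\omega_iY^i$ by $(n^{-1/2}\sum_i\omega_i)\bar Y$. By Hoeffding's inequality, this has sup-norm at most $C\delta L$, except with conditional probability $e^{-L}$. Apply Lemma 5 at $b\pm C\delta L$ with $z=5L$, and use (8). For each fixed $b$, with probability at least $1-9e^{-5L}$, all four bootstraps satisfy

$$|P^*(S^*\le b)-\Phi(b)|\le C\varepsilon. \tag{21}$$

Together with (19), this proves (a).

*Step 2: maxima and coverage.* For deterministic $c_j$, the distribution function $F_Z$ of $\phi(Z)$ is continuous. Apply (21) at its quantiles of orders $1/n,\dots,(n-1)/n$, and use monotonicity. With probability at least $1-n^{-2}$, the conditional distribution function of $\phi(S^*)$ is uniformly within $C\varepsilon$ of $F_Z$. By (19), so is the distribution function of $\phi(S)$.

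For $c_j=\hat\sigma_j$, use (19) and (21) with $b=C\sqrt L\,\mathbf 1$. They show that $\|S\|_\infty$ and $\|S^*\|_\infty$ are at most $C\sqrt L$, except with probability (respectively conditional probability) $C\varepsilon$. By (20), replacing $\hat\sigma_j$ by $1$ then changes $\phi(S)$ and $\phi(S^*)$ by at most $C\delta L$. By (8), the preceding conclusion holds with probability at least $1-n^{-1}$, with $F_Z$ computed for $c_j=1$. This proves (b).

On the same event, $\hat q_\alpha$ lies between the deterministic quantiles of $F_Z$ of orders $1-\alpha\pm C\varepsilon$. These are read as $\pm\infty$ when the order is outside $(0,1)$. Since the distribution function of $\phi(S)$ is within $C\varepsilon$ of $F_Z$, part (c) follows.

*Step 3: sub-exponential coordinates.* After standardizing, clip each coordinate to $[-3B\log(en),3B\log(en)]$, and let $R_{ij}$ be the residual. Then $Ee^{|R_{ij}|/B}\le1+2(en)^{-3}$. It follows that
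$$E|R_{ij}|\le2Bn^{-3},\qquad ER_{ij}^2\le4B^2n^{-3},$$
and that $\max_j\sum_i|R_{ij}|\le CBL$ with probability at least $1-e^{-5L}$.

Since $\varepsilon$ is small, the clipped coordinates have standard deviations in $[1/2,1]$. They satisfy (1) with $B'=12B\log(en)$. Put $\delta=B'/\sqrt n$.

For all three choices of weights, $\max_i|w_i|\le C\log(en)$ except with probability $1/n$. Outside these exceptional events, clipping changes $S$ and $S^*$ by at most $C\delta L$ in sup-norm. It changes each $\hat\sigma_j^2$ by at most
$$C(B'BL+B^2L^2)/n\le C\delta^2L^2\le C\delta\sqrt L.$$
Measure coordinates in units of the clipped standard deviations, let $Z$ be the Gaussian vector associated with the clipped data, and use $g\le C\sqrt L$. By (8), the bounds (19)–(21) pass from the clipped data to the original data. Step 2 used only these bounds and (8), so (a)–(c) follow. ∎

## 5. Proof of Theorem 2

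We hide a small set of coordinates whose means are shifted. They determine the maximum, but the sample does not reveal whether they are present.

**The model.** For a small absolute constant $c_0$, put
$$m=\big\lfloor\min\{\sqrt d,\exp(c_0n^{1/3})\}\big\rfloor,\qquad N_0=\frac{\log m}{10},\qquad a=e^{-21}N_0.$$
For large $n$, we have $m\ge\sqrt n/2$. For $\theta\in\{0,\pm\frac12\}^m$, let one observation have coordinates
$$Y_{kl}=\epsilon_k+\zeta s_l,\qquad1\le k,l\le m.$$
Here the $\epsilon_k$ are fair signs, $\zeta$ is Bernoulli$(a/n)$, and $s_l$ is a sign with mean $\theta_l$. All these variables are independent. Repeat a coordinate to reach dimension $d$. Every variance is at least one, so (1) holds with $B=3$.

Indexing observations by $i$,
$$\sqrt n\|S\|_\infty=\max_{k,l}\Big|\sum_i\epsilon_{ik}+\sum_i\zeta_is_{il}-a\theta_l\Big|.$$
Put $T=\max_k|\sum_i\epsilon_{ik}|$ and $N=\sum_i\zeta_i$. Chernoff's bound gives
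$$P(N>N_0)\le(ea/N_0)^{N_0}=m^{-2}.$$

**The laws of the maximum are separated.** Call $\theta$ *rich* if each of the values $\pm\frac12$ occurs at least $m^{1/3}/4$ times. Consider the $N\times m$ array of signs $s_{il}$ in the rows where $\zeta_i=1$.

- If $\theta=0$, then $\sqrt n\|S\|_\infty=T+N$, provided some column is all plus and some column is all minus.
- If $\theta$ is rich, then $\sqrt n\|S\|_\infty=T+N+a/2$, provided some column with $\theta_l=-\frac12$ is all plus and some column with $\theta_l=\frac12$ is all minus.

In either case, the proviso fails with probability at most
$$m^{-2}+2\exp(-4^{-N_0}m^{1/3}/4)=O(1/n).$$

The law of $T+N$ does not depend on $\theta$. The maximum of $m$ independent absolute standard normals lies, with probability at least $0.9$, in a fixed interval of length $C/\sqrt{\log m}$. Theorem 3 transfers this to $T/\sqrt n$ with error at most $Cc_0^{3/2}$. Also $N_0\le C\sqrt{n/\log m}$. For small $c_0$, it follows that $T+N$ lies, with probability at least $1/2$, in a fixed interval of length $C\sqrt{n/\log m}$.

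By pigeonholing, some interval $(t_0-a/2,t_0]$ contains $T+N$ with probability at least $4\eta$, where
$$\eta=c\,\frac{\log^{3/2}m}{\sqrt n}\ge c'\min\Big\{1,\frac{\log^{3/2}d}{\sqrt n}\Big\}.$$
Thus, for large $n$ and every rich $\theta$,

$$P_0(\sqrt n\|S\|_\infty\le t_0)-P_\theta(\sqrt n\|S\|_\infty\le t_0)>2\eta. \tag{22}$$

**The samples are indistinguishable.** Draw the $\theta_l$ independently, giving each of the values $\pm\frac12$ probability $m^{-2/3}/2$. Then $\theta$ is rich with probability $1-o(1)$.

Given all the $\epsilon_{ik}$ and $\zeta_i$, the sample is a function of the $N\times m$ array above. Under the mixture, its columns are independent. A column of $N$ signs with mean $\pm\frac12$ has chi-square divergence $(5/4)^N-1$ from a fair column. By convexity, each mixed column therefore has divergence at most $m^{-4/3}(5/4)^N$. For $N\le N_0$, the whole array has divergence at most
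$$\exp\big(m^{-1/3}(5/4)^{N_0}\big)-1=o(1).$$
So the total variation distance between the sample law at $\theta=0$ and the mixture over rich $\theta$ is $o(1)$.

Suppose that $\hat F(t_0/\sqrt n)$ were within $\eta$ of its target with probability at least $2/3$, both at $\theta=0$ and at every rich $\theta$. By (22), it would give a test between these two laws whose error probabilities sum to at most $2/3$. This is impossible for large $n$. ∎

## References

[1] S. Arlot, G. Blanchard and E. Roquain. Some nonasymptotic results on resampling in high dimension, I: Confidence regions; II: Multiple tests. *Ann. Statist.* 38 (2010), 51–82 and 83–99.

[2] V. Chernozhukov, D. Chetverikov and K. Kato. Gaussian approximations and multiplier bootstrap for maxima of sums of high-dimensional random vectors. *Ann. Statist.* 41 (2013).

[3] H. Deng and C.-H. Zhang. Beyond Gaussian approximation: Bootstrap for maxima of sums of independent random vectors. *Ann. Statist.* 48 (2020).

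[4] V. Chernozhukov, D. Chetverikov, K. Kato and Y. Koike. Improved central limit theorem and bootstrap approximations in high dimensions. *Ann. Statist.* 50 (2022).

[5] V. Chernozhukov, D. Chetverikov and Y. Koike. Nearly optimal central limit theorem and bootstrap approximations in high dimensions. *Ann. Appl. Probab.* 33 (2023).

[6] X. Fang, Y. Koike, S.-H. Liu and Y.-K. Zhao. High-dimensional central limit theorems by Stein's method in the degenerate case. arXiv:2305.17365.

[7] M. E. Lopes and R. Masini. High-dimensional Gaussian and bootstrap approximation: Near $1/\sqrt n$ rates with general covariance. arXiv:2611.17923.

[8] V. Chernozhukov and D. Chetverikov. High-dimensional moderate deviations and Gaussian bootstrap over rectangles. arXiv:2612.11551.

[9] R. Zinovev. Confidence regions for a mean from sign-flipped residuals. arXiv:2611.40514.

[10] Z. Gao and W. Zhang. Cubic-root Gaussian approximation under unrestricted covariance. arXiv:2608.30221.

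[11] V. Chernozhukov, D. Chetverikov, K. Kato and Y. Koike. Sharp high-dimensional Gaussian approximations over rectangles without covariance restrictions. arXiv:2611.21474.

[12] P. M. Aronow and P. Lopatto. Optimal central limit theorem for bounded random variables in high dimensions. arXiv:2609.07067.

[13] A. Prékopa. On logarithmic concave measures and functions. *Acta Sci. Math. (Szeged)* 34 (1973).

[14] F. Nazarov. On the maximal perimeter of a convex set in $\mathbb R^n$ with respect to a Gaussian measure. In *Geometric Aspects of Functional Analysis*, Lecture Notes in Math. 1807, Springer, 2003.

[15] S. Boucheron, G. Lugosi and P. Massart. *Concentration Inequalities*. Oxford University Press, 2013.
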